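\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{stw}[tw]{Proposition}
\theoremstyle{definition}
\newtheorem*{df}{Definition}
\newtheorem{uw}[tw]{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CA}{\mathcal{A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Energy of truncates and uniqueness of distributional solutions
of elliptic equations with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study equations of $p$-Laplace type in $D\subset\BR^d$ with
measurable coefficients and finite signed measure data. We ask when a
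distributional solution $u$ whose truncates $T_k(u)$ have finite
energy must be a renormalized solution. We prove that this is always
so if $p>d-1$. For $p\le d-1$ it is so if
$|\nabla u|^p(1+|u|)^{-\theta}$ is integrable, where
$\theta=(d-1)/(d-p)$. In particular, smooth test functions and the
classical bound $O(k)$ on the energy of $T_k(u)$ suffice to single out
the entropy, duality or probabilistic solution. Both thresholds are
sharp: for $p\le d-1$ uniqueness fails among solutions whose truncates
have energy $o(k^\theta)$, for the $p$-Laplacian with $p\neq2$ and for
some linear uniformly elliptic operators.
\end{abstract}
{\em Keywords:} Elliptic equation, Measure data, Distributional
solution, Renormalized solution, Uniqueness, Lipschitz truncation.
\medskip\\
{\em Mathematics Subject Classification:} Primary 35R06, 35A02;
Secondary 35J92, 35J61, 60H30.

\section{Introduction}

Let $D$ be a bounded open subset of $\BR^d$, $d\ge2$, let
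$1<p\le d$, and let $a:D\times\BR^d\to\BR^d$ be a Carath\'eodory
function of growth $p-1$. This paper concerns the problem
\begin{equation}\label{eq1.1}
-\dv a(x,\nabla u)=\mu\ \text{ in }D,\qquad u=0\ \text{ on }\partial D,
\end{equation}
where $\mu$ is a finite signed measure, and its semilinear version
with $f(x,u)+\mu$ on the right-hand side. The model operators are the
$p$-Laplacian and linear divergence form operators with bounded
measurable coefficients.

For monotone $a$, problem \eqref{eq1.1} has a distributional solution
whose truncates $T_k(u)=\max\{-k,\min\{u,k\}\}$ lie in $W^{1,p}_0(D)$
and satisfy
\begin{equation}\label{eq1.2}
\int_D|\nabla T_k(u)|^p\,dx\le Ck,\qquad k\ge1
\end{equation}
(see \cite{BG,BBGGPV,DMOP}). The distributional equation alone does
not determine $u$; see \cite{Serrin,Prignet,AFS} for linear operators
and \cite{CT} for the $p$-Laplacian. The existing theories therefore
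ask for more. One may require a duality formula \cite{Stampacchia},
entropy inequalities \cite{BBGGPV,BGO}, a renormalized equation
together with a condition on the energy at infinity \cite{DMOP}, or
superharmonicity \cite{KKT}. For operators associated with Dirichlet
forms, Klimsiak and Rozkosz \cite{KR} define solutions by a nonlinear
Feynman--Kac formula and then prove \eqref{eq1.2} for them. Very
recently De Filippis, Kuusi and Mingione \cite{DKM} proved uniqueness
of renormalized solutions for arbitrary $\mu$, for a class of
operators containing the $p$-Laplacian with $2<p<d$.

In one form or another, each of these notions allows test functions
that are not smooth. Results using only smooth test functions require
$\nabla u$ to be integrable with exponents close to $p$ (see
\cite{IS,Lewis,GIS,DHM}), and for measure data this is available only
when $p$ is close to $d$. On the other hand, the pathological
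solutions quoted above have truncates of infinite energy. They
therefore leave open a basic question: once the truncates are known to
have finite energy, is anything more than the distributional equation
needed? To our knowledge the answer was not known even for linear
operators, $\mu=0$ and $u$ satisfying \eqref{eq1.2}.

We give a sharp answer. We use the following assumptions, of which
(A1) is in force throughout.
\begin{enumerate}
\item[(A1)] $a(x,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^p$ and
$|a(x,\xi)|\le\Lambda|\xi|^{p-1}$ for some $\Lambda\ge1$.
\item[(A2)] $(a(x,\xi)-a(x,\xi'))\cdot(\xi-\xi')>0$ whenever
$\xi\ne\xi'$.
\item[(D)] $\liminf_{r\to0}r^{-d}|B(x,r)\setminus D|>0$ for every
$x\in\partial D$.
\end{enumerate}
Condition (D) holds for Lipschitz domains. By a {\em weak solution} we
mean a distributional solution whose truncates belong to
$W^{1,p}_0(D)$ (see Section \ref{sec2}). For $p\le d-1$ put
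\[
\theta=\frac{d-1}{d-p}\in(1,p],
\]
and consider the condition
\begin{enumerate}
\item[(E)] either $p>d-1$, or $p\le d-1$ and
$\displaystyle\int_D\frac{|\nabla u|^p}{(1+|u|)^{\theta}}\,dx<\infty$.
\end{enumerate}
It holds if the energy of $T_k(u)$ is $O(k^\alpha)$ for some
$\alpha<\theta$, and in particular under \eqref{eq1.2}.

Our first main result (Theorem \ref{th3.3}) says that under (D) a
function is a renormalized solution of \eqref{eq1.1} if and only if it
is a weak solution satisfying (E). No monotonicity is needed, and
$\mu$ may charge sets of zero capacity. Every uniqueness theorem for
renormalized solutions thus becomes one for distributional solutions.
For instance, for uniformly elliptic divergence form operators the
estimate \eqref{eq1.2} obtained in \cite{KR} characterizes the
probabilistic solution among the distributional ones. In the plane no
estimate is needed, whatever the value of $p$.

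Our second main result (Theorem \ref{th4.4}) shows that neither $d-1$
nor $\theta$ can be improved. If $p\le d-1$ and $p\ne2$, then for
every $\mu$ the equation $-\Delta_pu=\mu$ has infinitely many
nonnegative weak solutions with
\begin{equation}\label{eq1.3}
\int_D|\nabla T_k(u)|^p\,dx=o(k^{\theta}),\qquad k\to\infty.
\end{equation}
For $p=2$ and $d\ge3$ there is a nonzero weak solution of
$\dv(c\nabla u)=0$ satisfying \eqref{eq1.3}, with a scalar coefficient
$c$ as close to $1$ as we please.

The proof of the first result has two steps. We first show that
bounded Sobolev functions which vanish where $|u|$ is large are
admissible test functions. For this we use the Lipschitz truncation of
Acerbi and Fusco \cite{AF}, which Lewis \cite{Lewis} applied to very
weak solutions. Since the flux is merely integrable, we build the
partition of unity from cut-off functions that vary only across
spheres on which $u$ is under control. Choosing radial cut-offs by
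means of the Sobolev inequality on spheres is an idea we take from
Bella and Sch\"affner \cite{BS}. In the second step we show that the
singular masses carried by $\{u=+\infty\}$ and $\{u=-\infty\}$ cannot
cancel or sit on $\partial D$. For $p>2$ and strongly monotone $a$, a
statement of this kind is proved in \cite[Proposition 7.1]{DKM},
assuming that $\dv a(x,\nabla T_k(u))$ are uniformly bounded measures.
We give a short argument valid for all $p$. The counterexamples come
from an iteration of convex integration type in which the error is
moved onto thin tubes, in the spirit of \cite{MS}. The tubes can be
lifted to high levels at almost no cost because a segment has zero
capacity when $p\le d-1$.

Section \ref{sec2} contains the integration by parts formula. In
Section \ref{sec3} we identify weak solutions with renormalized ones,
and in Section \ref{sec4} we construct the counterexamples.
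Consequences for uniqueness and for probabilistic solutions are drawn
in Section \ref{sec5}.

\section{Integration by parts}\label{sec2}

Functions on $D$ are extended by zero, $p'=p/(p-1)$, and $M$ is the
Hardy--Littlewood maximal operator. By $\cp$ we denote the capacity of
$W^{1,p}(\BR^d)$, and ``q.e.'' refers to it. A Sobolev function is
identified with the limit of its averages over small balls. Then q.e.
point is a Lebesgue point, and a sequence converging in $W^{1,p}$ has
a subsequence converging q.e. (see \cite{MZ}).

$\MM_b(D)$ is the space of finite signed Borel measures on $D$. Each
such measure is uniquely the sum $\mu=\mu_d+\mu_c$ of a {\em diffuse}
measure, which vanishes on sets of zero capacity, and a
{\em concentrated} one, which is carried by such a set.

$\TT(D)$ is the set of measurable a.e. finite $u$ with
$T_k(u)\in W^{1,p}_0(D)$ for all $k>0$. As in \cite{BBGGPV}, $\nabla u$
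is defined by $\nabla T_k(u)=\mathbf 1_{\{|u|<k\}}\nabla u$. We define
$u$ q.e., with values in $[-\infty,\infty]$, as $\lim_kT_k(u)$. By
$W(u)$ we denote the set of $w\in W^{1,p}_0(D)\cap L^\infty(D)$ which
vanish a.e. on $\{|u|>k\}$ for some $k$.

\begin{df}
A function $u\in\TT(D)$ is a weak solution of \eqref{eq1.1} if
$|\nabla u|^{p-1}\in L^1_{loc}(D)$ and
\[
\int_Da(x,\nabla u)\cdot\nabla\varphi\,dx=\int_D\varphi\,d\mu,
\qquad\varphi\in C_c^\infty(D).
\]
\end{df}

For $v\in W^{1,p}(\BR^d)$ put
\[
\NN v(y)=\sup_{0<r\le1}\Big(\fint_{B(y,r)}
(|v|^p+r^p|\nabla v|^p)\,dx\Big)^{1/p}.
\]

\begin{lm}\label{lm2.1}
$\cp(\{\NN v>t\})\le Ct^{-p}\|v\|^p_{W^{1,p}}$ for every $t>0$.
\end{lm}
\begin{proof}
By Poincar\'e's inequality, $\NN v\le C(Mv+\NN_0v)$, where
\[
(\NN_0v)^p(y)=\sup_{0<r\le1}r^{p-d}\int_{B(y,r)}|\nabla v|^p\,dx.
\]
The set $\{Mv>t\}$ is open and $M$ is bounded on $W^{1,p}(\BR^d)$ by
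\cite{Kinnunen}. This gives the estimate for $Mv$. The set
$\{\NN_0v>t\}$ is covered by balls $B(y_i,5r_i)$ such that $r_i\le1$,
the $B(y_i,r_i)$ are disjoint and
$r_i^{d-p}\le t^{-p}\int_{B(y_i,r_i)}|\nabla v|^p\,dx$. Since
$\cp(B(y_i,5r_i))\le Cr_i^{d-p}$, the estimate for $\NN_0v$ follows.
\end{proof}

The next lemma is the only place where (E) is used directly.

\begin{lm}\label{lm2.2}
Let $u\in\TT(D)$ satisfy {\rm(E)} and let $k,\varepsilon>0$. There are
a set $Z$ with $\cp(Z)<\varepsilon$, a number $r_0>0$ and a
nonnegative $g\in L^1(\BR^d)$ with the following property. If
$r\le r_0$ and $(B(x,8r)\cap\{|u|\le k\})\setminus Z$ has positive
measure, then there is a measurable set $I\subset(r,2r)$ such that
$|I|\ge r/2$ and
\begin{equation}\label{eq2.1}
\int_{\{y:\,|y-x|\in I\}}|\nabla u|^{p-1}\,dy
\le r^{d/p}\Big(\int_{B(x,2r)}g\,dy\Big)^{1/p'}.
\end{equation}
\end{lm}
\begin{proof}
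Put
\[
v=\begin{cases}
(1+|u|)^{1-\theta/p}-1,&p<d-1,\\
\log(1+|u|),&p=d-1,\\
T_1((|u|-k)^+),&p>d-1.
\end{cases}
\]
Then $v\in W^{1,p}_0(D)$. In the first two cases this holds because,
by (E), the truncates of $v$ are bounded in that space. Let
$\delta=\delta(d,p)\in(0,1)$ be small. By Lemma \ref{lm2.1} we can
write $v=\phi+v_1$, where $\phi\in C_c^\infty(\BR^d)$ and
$Z=\{\NN v_1>\delta\}$ has capacity less than $\varepsilon$. Choose
$r_0\le1/10$ with $10r_0\|\nabla\phi\|_\infty\le\delta$.

Let $x,r$ be as in the statement. Pick a Lebesgue point
$y_0\in B(x,8r)\setminus Z$ of $v$; if $p>d-1$, we can pick it so that
$v(y_0)=0$. Since $B(x,2r)\subset B(y_0,10r)$, Fubini's theorem and
Chebyshev's inequality give a set $I\subset(r,2r)$ with $|I|\ge r/2$
such that for $s\in I$ the restriction of $v_1$ to
$S=\partial B(x,s)$ belongs to $W^{1,p}(S)$ and
\begin{equation}\label{eq2.2}
\fint_S(|v_1|^p+s^p|\nabla v_1|^p)\le C(d,p)\,\delta^p.
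\end{equation}

Let $p>d-1$. Morrey's inequality on $S$ gives $|v_1|\le C\delta$
there. Moreover $|\phi(y_0)|=|v_1(y_0)|\le\delta$, so
$|\phi|\le2\delta$ on $S$. For $\delta$ small it follows that $v<1$,
that is $|u|<k+1$, a.e. on $\{y:|y-x|\in I\}$. H\"older's inequality
now gives \eqref{eq2.1} with $g=C|\nabla T_{k+1}(u)|^p$.

If $p<d-1$, then $1-\theta/p=\frac{(p-1)(d-1-p)}{p(d-p)}$, and hence
\[
(1+|u|)^{\theta(p-1)}=(1+v)^{\frac{p(d-1)}{d-1-p}}.
\]
The last exponent is the Sobolev exponent of $W^{1,p}(S)$. If $p=d-1$,
then $(1+|u|)^{\theta(p-1)}=e^{p(p-1)v}$. By \eqref{eq2.2} and the
inequality of Sobolev or of Trudinger on $S$, in both cases
$\fint_S(1+|u|)^{\theta(p-1)}\le C$ for a.e. $s\in I$, where $C$
depends only on $d,p,\|\phi\|_\infty$. H\"older's inequality gives
\eqref{eq2.1} with $g=C|\nabla u|^p(1+|u|)^{-\theta}$.
\end{proof}

\begin{stw}\label{prop2.3}
Let $u\in\TT(D)$ satisfy {\rm(E)}. Let $b\in L^1_{loc}(D;\BR^d)$
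satisfy $|b|\le\Lambda|\nabla u|^{p-1}$ and $-\dv b=\mu\in\MM_b(D)$ in
the sense of distributions. Then
\begin{equation}\label{eq2.3}
\int_Db\cdot\nabla w\,dx=\int_Dw\,d\mu_d,\qquad w\in W(u).
\end{equation}
\end{stw}
\begin{proof}
{\em Step 1. Reduction.} Fix $k$ and consider only functions $w$
vanishing a.e. on $\{|u|>k\}$. Since $b\in L^{p'}(\{|u|\le k\})$,
identity \eqref{eq2.3} passes to $W^{1,p}$-limits of uniformly bounded
sequences of such functions. We may assume that $0\le w\le1$.
Replacing $w$ by $\min\{w,\varphi_n^+\}$, where
$C_c^\infty(D)\ni\varphi_n\to w$, we may also assume that $w$ has
compact support in $D$.

Let $Z_n$ be the set of Lemma \ref{lm2.2} for $\varepsilon=1/n$, and
let $N$ be a set of zero capacity carrying $\mu_c$. There are
functions $0\le e_n\le1$, equal to $1$ on an open set containing
$Z_n\cup N$, such that $e_n\to0$ in $W^{1,p}(\BR^d)$. Then
$w(1-e_n)\to w$. We may therefore fix $Z,r_0,g$ as in Lemma
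\ref{lm2.2} and assume that $w=0$ on an open set $O\supset Z\cup N$.

{\em Step 2. Lipschitz truncation.} For $t>0$ let
$G=\{M|\nabla w|>t\}$. This set is open and bounded, and $t^p|G|\to0$
as $t\to\infty$. Cover $G$ by balls $B_i=B(x_i,r_i)$ with
$r_i=\dist(x_i,G^c)/8$ such that the balls $\frac15B_i$ are disjoint.
If $2B_i$ meets $2B_j$, then $r_j\le\frac53r_i$ and $B_j\subset7B_i$.
The balls $2B_i$ thus have bounded overlap. Also $\sup_ir_i\to0$ as
$t\to\infty$, so we may assume that $r_i\le r_0$.

Call $i$ active if $w$ does not vanish a.e. on $8B_i$. For active $i$
Lemma \ref{lm2.2} applies to $B_i$ and gives a set $I_i$. For the
other $i$ put $I_i=(r_i,2r_i)$. Define
\[
\eta_i(y)=\frac{|I_i\cap(|y-x_i|,\infty)|}{|I_i|},\qquad
w_i=\fint_{B_i}w\,dx,\qquad
w^t=\begin{cases}w&\text{on }G^c,\\
\sum_iw_i\eta_i\big/\sum_i\eta_i&\text{on }G.\end{cases}
\]
We have $\mathbf 1_{B_i}\le\eta_i\le\mathbf 1_{2B_i}$ and
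$|\nabla\eta_i|\le2r_i^{-1}\mathbf 1_{S_i}$, where
$S_i=\{y:|y-x_i|\in I_i\}$.

If $y\notin G$ and $|z-y|\le8r$, then Poincar\'e's inequality and a
telescoping sum give $|w(y)-\fint_{B(z,r)}w|\le Ctr$. It follows that
$w$ is $Ct$-Lipschitz on $G^c$, and that
\[
|w^t-w(y_i)|+|w^t-w_i|\le Ctr_i\quad\text{on }2B_i,
\]
where $y_i$ is a point of $G^c$ nearest to $x_i$. On $G$ we have
$\sum_i\eta_i\ge1$ and
\[
\nabla w^t=\sum_i(w_i-w^t)\nabla\eta_i\Big/\sum_i\eta_i .
\]
Hence $w^t$ is Lipschitz on $\BR^d$. If $i$ is not active, then
$w^t=w_i=0$ on $2B_i$. So for large $t$ the support of $w^t$ is a
compact subset of $D$, and
$|\nabla w^t|\le Ct\sum_{i\ \rm active}\mathbf 1_{S_i}$ a.e. on $G$.
By \eqref{eq2.1} and H\"older's inequality,
\begin{equation}\label{eq2.4}
\int_G|b||\nabla w^t|\,dx
\le Ct\sum_ir_i^{d/p}\Big(\int_{2B_i}g\,dx\Big)^{1/p'}
\le Ct|G|^{1/p}\|g\|_{L^1}^{1/p'}\longrightarrow0.
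\end{equation}

{\em Step 3. Passage to the limit.} By mollification,
$\int b\cdot\nabla w^t\,dx=\int w^t\,d\mu$. Since
$\nabla w^t=\nabla w$ a.e. on $G^c$ and $b\cdot\nabla w\in L^1$, it
follows from \eqref{eq2.4} that the left-hand side tends to
$\int b\cdot\nabla w\,dx$. Next, $0\le w^t\le1$ and $w^t\to w$ at every
Lebesgue point of $w$. Thus $w^t\to w$ q.e. and $w^t\to0$ everywhere
on $O$. The right-hand side therefore tends to $\int w\,d\mu_d$.
\end{proof}

\section{Weak solutions and renormalized solutions}\label{sec3}

For $u\in\TT(D)$ we write $b=a(\cdot,\nabla u)$ and
\[
\lambda_{n,\pm}=\frac1n\mathbf 1_{\{n<\pm u<2n\}}\,b\cdot\nabla u\,dx,
\qquad h_n(s)=\min\{1,(2-|s|/n)^+\}.
\]
We recall \cite[Definition 2.21]{DMOP}, one of the four equivalent
definitions given in that paper.

\begin{df}
A function $u\in\TT(D)$ is a renormalized solution of \eqref{eq1.1} if
\begin{enumerate}
\item[(a)] $|\nabla u|^{p-1}\in L^q(D)$ for every $q<d/(d-1)$,
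\item[(b)] $\int_Db\cdot\nabla(h(u)\varphi)\,dx
=\int_Dh(u)\varphi\,d\mu_d$ for all compactly supported Lipschitz $h$
and all $\varphi\in W^{1,p}(D)\cap L^\infty(D)$ with
$h(u)\varphi\in W^{1,p}_0(D)$,
\item[(c)] $\int\varphi\,d\lambda_{n,\pm}\to\int\varphi\,d\mu_c^{\pm}$
for every bounded continuous $\varphi$ on $D$.
\end{enumerate}
\end{df}

In the next two lemmas $u$ is a weak solution of \eqref{eq1.1}
satisfying (E), so that \eqref{eq2.3} holds. The function $-u$ is then
a weak solution for the field $-a(x,-\xi)$ and the measure $-\mu$. It
is therefore enough to prove the statements concerning $u^+$.

\begin{lm}\label{lm3.1}
The function $u$ satisfies \eqref{eq1.2} and {\rm(a)}, it is finite
q.e., and $|u|^{p-1}\in L^1(D)$. The measures $\lambda_{n,\pm}$
converge weakly on $\bar D$ to nonnegative concentrated measures
$\lambda_\pm$, and $\lambda_+-\lambda_-=\mu_c$ on $D$. There is a
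finite nonnegative diffuse measure $\sigma_+$ on $\bar D$ such that
\begin{align}\label{eq3.1}
\int_{\{u>0\}}b\cdot\big(H'(u)\varphi\nabla u+H(u)\nabla\varphi\big)\,dx
&=\int_{\{u>0\}}H(u)\varphi\,d\mu_d\notag\\
&\quad+H(\infty)\int\varphi\,d\lambda_+-H(0)\int\varphi\,d\sigma_+
\end{align}
for all $\varphi\in C^1(\BR^d)$ and all Lipschitz $H$ on $[0,\infty)$
satisfying $|H'(s)|\le C(1+s)^{-1-\beta}$ for some $C,\beta>0$.
\end{lm}
\begin{proof}
For $0<\varepsilon\le1\le n$ put
\[
\chi=\varepsilon^{-1}T_\varepsilon(u^+)h_n(u),\qquad
\sigma_\varepsilon=\varepsilon^{-1}\mathbf 1_{\{0<u<\varepsilon\}}\,
b\cdot\nabla u\,dx.
\]
Taking $w=\chi H(u^+)\varphi$ in \eqref{eq2.3} we get
\begin{equation}\label{eq3.2}
\int\chi\,b\cdot\big(H'(u^+)\varphi\nabla u+H(u^+)\nabla\varphi\big)\,dx
=\int H(u^+)\varphi\,
(\chi\,d\mu_d+d\lambda_{n,+}-d\sigma_\varepsilon).
\end{equation}
For $H=\varphi=1$ this gives
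$|\lambda_{n,+}(D)-\sigma_\varepsilon(D)|\le\|\mu\|_{TV}$. Fixing first
$\varepsilon=1$ and then $n=1$, we see that both families of measures
are bounded. The same holds for $-u$, and summing over dyadic $n$ we
obtain \eqref{eq1.2}. By Sobolev's inequality, \eqref{eq1.2} implies
(a) and $|u|^{p-1}\in L^1(D)$ (see \cite[Section 4]{BBGGPV}). It also
implies that $T_k(u)/k\to0$ in $W^{1,p}(\BR^d)$, so $u$ is finite q.e.

Now \eqref{eq3.2} with $H=1$ shows that $\lambda_{n,+}$ has a weak
limit $\lambda_+$ as $n\to\infty$, and that $\sigma_\varepsilon$ has a
weak limit $\sigma_+$ as $\varepsilon\to0$. By \eqref{eq1.2}, the
function $H'(u)|\nabla u|^p$ is integrable on $\{u>0\}$. Hence
\eqref{eq3.1} follows from \eqref{eq3.2} by dominated convergence.
Taking $w=h_n(u)\varphi$ with $\varphi\in C_c^\infty(D)$ in
\eqref{eq2.3} and letting $n\to\infty$, we get
$-\dv b=\mu_d+\lambda_+-\lambda_-$ in $D$. Thus
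$\lambda_+-\lambda_-=\mu_c$ on $D$.

Finally, let $B$ be an open ball containing $\bar D$ and let
$b_+=\mathbf 1_{\{u>0\}}b$. By \eqref{eq3.1} with $H=1$,
\[
-\dv b_+=\mathbf 1_{\{u>0\}}\mu_d+\lambda_+-\sigma_+\quad\text{in }B.
\]
Apply Proposition \ref{prop2.3} in $B$ to $b_+$ and $w=h_n(u)\varphi$,
where $\varphi\in C_c^\infty(B)$. Comparing the result with
\eqref{eq3.1} for $H=h_n$, we find that
\[
\int h_n(u)\varphi\,d(\lambda_+-\sigma_+)_d=-\int\varphi\,d\sigma_+.
\]
Letting $n\to\infty$ gives $(\lambda_+-\sigma_+)_d=-\sigma_+$. So
$\sigma_+$ is diffuse and $\lambda_+=(\lambda_+-\sigma_+)_c$ is
concentrated.
\end{proof}

Let $\sigma_-$ be the corresponding measure for $-u$ and put
$\nu=|\mu_d|+\sigma_++\sigma_-$. Let $\kappa=d/(d-1)$. Fix $\gamma>0$
so small that $q=p-1-\gamma$ satisfies $(1+\gamma)(p-1)\le\kappa q$.
For a given $x\in\BR^d$ write $B_r=B(x,r)$ and
\[
\Psi_\pm(r)=r^{d-p}\Big(\fint_{B_r}(u^\pm)^q\,dy\Big)^{(p-1)/q}.
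\]
The following estimates rest on Moser's choice of test functions.

\begin{lm}\label{lm3.2}
{\rm(i)} $\lambda_\pm(B_r)\le C\big(\Psi_\pm(4r)+\nu(B_{4r})\big)$ for
every $r>0$.

{\rm(ii)} For any $c,\varepsilon>0$ there is $C_{c,\varepsilon}$ such
that if $|B_r\cap\{u^\pm=0\}|\ge c|B_r|$, then
\[
\Psi_\pm(r)\le\varepsilon\Psi_\pm(2r)+C_{c,\varepsilon}\,\nu(B_{2r}).
\]
\end{lm}
\begin{proof}
We use only (A1) and \eqref{eq3.1}. They are preserved when $u,b$ are
replaced by $u(x+r\,\cdot)$, $r^{p-1}b(x+r\,\cdot)$ and the measures by
$r^{p-d}$ times their images. So we may assume that $r=1$.

Write $z=u^+$. Let $R\in\{1,2\}$, $\beta\in\{\gamma,p-1\}$ and
$t>\nu(B_{2R})^{1/(p-1)}$. Let $\eta\in C_c^1(B_{2R})$ be a standard
cut-off function equal to $1$ on $B_R$. From \eqref{eq3.1} with
$H(s)=(s+t)^{-\beta}$ and $\varphi=\eta^p$ we get
\[
\frac\beta\Lambda\int\eta^p\frac{|\nabla z|^p}{(z+t)^{1+\beta}}\,dy
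\le p\Lambda\int\eta^{p-1}|\nabla\eta|
\frac{|\nabla z|^{p-1}}{(z+t)^{\beta}}\,dy+t^{p-1-\beta}.
\]
The left-hand side is finite by \eqref{eq1.2}. By Young's inequality,
\begin{equation}\label{eq3.3}
\int_{B_R}\frac{|\nabla z|^p}{(z+t)^{1+\beta}}\,dy
\le C\int_{B_{2R}}(z+t)^{p-1-\beta}\,dy.
\end{equation}
Put $J=\int_{B_{2R}}(z+t)^q\,dy$, so that
$J^{(p-1)/q}\le C(\Psi_+(2R)+t^{p-1})$. By \eqref{eq3.3} with
$\beta=\gamma$, the norm of $(z+t)^{q/p}$ in $W^{1,p}(B_R)$ is at most
$CJ^{1/p}$. Sobolev's inequality therefore yields
\begin{equation}\label{eq3.4}
\int_{B_R}(z+t)^{\kappa q}\,dy\le CJ^\kappa.
\end{equation}

(i) Take $R=2$. By H\"older's inequality, \eqref{eq3.3} and
\eqref{eq3.4},
\[
\int_{B_2}|\nabla z|^{p-1}\,dy
\le CJ^{1/p'}\Big(\int_{B_2}(z+t)^{(1+\gamma)(p-1)}\,dy\Big)^{1/p}
\le CJ^{(p-1)/q}.
\]
On the other hand, \eqref{eq3.1} with $H=1$ gives
$\lambda_+(B_1)\le C\int_{B_2}|\nabla z|^{p-1}\,dy+\nu(B_2)$. It
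remains to let $t^{p-1}\downarrow\nu(B_4)$.

(ii) Take $R=1$. By \eqref{eq3.3} with $\beta=p-1$, we have
$\int_{B_1}|\nabla\log(1+z/t)|^p\,dy\le C$. Since $z$ vanishes on a
fraction $c$ of $B_1$, Poincar\'e's inequality gives
$|B_1\cap\{z>Kt\}|\le C_c(\log K)^{-p}$ for $K>1$. By H\"older's
inequality and \eqref{eq3.4},
\[
\int_{B_1}z^q\,dy\le C(Kt)^q+C_c(\log K)^{-p/d}J.
\]
Choose $K$ large and let $t^{p-1}\downarrow\nu(B_2)$.
\end{proof}

We are ready to prove the first main result.

\begin{tw}\label{th3.3}
Assume {\rm(A1), (D)} and let $\mu\in\MM_b(D)$. The following are
equivalent:
\begin{enumerate}
\item[\rm(i)] $u$ is a renormalized solution of \eqref{eq1.1},
\item[\rm(ii)] $u$ is a weak solution of \eqref{eq1.1} satisfying
\eqref{eq1.2},
\item[\rm(iii)] $u$ is a weak solution of \eqref{eq1.1} satisfying
{\rm(E)}.
\end{enumerate}
In particular, if $p>d-1$, then every weak solution is a renormalized
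solution.
\end{tw}
\begin{proof}
Assume (i). Then (c) with $\varphi=1$ gives \eqref{eq1.2}, and taking
$h=h_n$ in (b) and letting $n\to\infty$ shows that $u$ is a weak
solution. Since $\theta>1$, (ii) implies (iii) by summation over
dyadic levels.

Assume (iii). Conditions (a) and (b) follow from Lemma \ref{lm3.1} and
Proposition \ref{prop2.3}. We claim that
\begin{equation}\label{eq3.5}
\lambda_+\wedge\lambda_-=0,\qquad\lambda_\pm(\partial D)=0.
\end{equation}
Granting this, $\lambda_\pm=\mu_c^\pm$ by Lemma \ref{lm3.1}. Since the
limits do not charge $\partial D$, weak convergence on $\bar D$ then
gives (c).

Let $\rho$ be $\lambda_+\wedge\lambda_-$, or the restriction of
$\lambda_+$ or of $\lambda_-$ to $\partial D$, and suppose that
$\rho\ne0$. The measure $\rho$ is concentrated, hence singular with
respect to the diffuse measure $\nu+dx$. By the Besicovitch
differentiation theorem,
\[
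\nu(B_r)+r^d=o(\rho(B_r)),\qquad r\to0,
\]
for $\rho$-a.e. centre $x$. Fix such a point, lying on $\partial D$ in
the last two cases. Put $\Phi_\pm(r)=\Psi_\pm(r)+\nu(B_r)$. Clearly
\begin{equation}\label{eq3.6}
\Phi_\pm(r)+\Phi_\pm(2r)\le C\Phi_\pm(8r).
\end{equation}
For each sign such that $\rho\le\lambda_\pm$, Lemma \ref{lm3.2}(i)
gives
\begin{equation}\label{eq3.7}
\nu(B_{2r})+r^d=o(\Phi_\pm(8r)).
\end{equation}
For such a sign and any $c,\varepsilon>0$, it follows from Lemma
\ref{lm3.2}(ii), \eqref{eq3.6} and \eqref{eq3.7} that for all small
$r$,
\begin{equation}\label{eq3.8}
|B_r\cap\{u^\pm=0\}|\ge c|B_r|\quad\Longrightarrow\quad
\Phi_\pm(r)\le\varepsilon\Phi_\pm(8r).
\end{equation}

If $\rho=\lambda_+\wedge\lambda_-$, put $\Pi=\Phi_+\Phi_-$. For each
$r$, one of $u^+,u^-$ vanishes on half of $B_r$. We apply
\eqref{eq3.8} to that sign and \eqref{eq3.6} to the other. If $\rho$
is the restriction of $\lambda_\pm$ to $\partial D$, put
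$\Pi=\Phi_\pm^2$. By (D), the premise of \eqref{eq3.8} then holds for
some $c$ and all small $r$. In every case $\Pi(r)=o(\Pi(8r))$, so
$\Pi(8^{-j})$ tends to zero faster than any geometric sequence. But
$\Pi(8r)\ge r^{2d}$ for small $r$ by \eqref{eq3.7}. This contradiction
proves \eqref{eq3.5}.
\end{proof}

\begin{uw}
(i) The proof uses only the two inequalities between $b$ and
$\nabla u$ given by (A1). Hence $a$ may also depend on $u$, and any
integrable lower order term may be included in $\mu$.

(ii) Without (D) the proof shows that (iii) implies (a), (b), and (c)
for $\varphi\in C_c(D)$. Some condition on $D$ is needed for the full
statement. In the punctured unit ball the function
$|x|^{(p-d)/(p-1)}-1$, or $-\log|x|$ if $p=d$, is a weak solution of
$\Delta_pu=0$ satisfying \eqref{eq1.2}.
\end{uw}

\section{Nonuniqueness at the critical growth}\label{sec4}

In this section $1<p\le d-1$, the set $D$ is nonempty, and besides
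(A1) we assume
\begin{enumerate}
\item[(A3)] $a=a(\xi)$ is continuous, odd and positively homogeneous
of degree $p-1$, and $e\cdot a$ is not linear for any unit vector $e$.
\end{enumerate}
The field $|\xi|^{p-2}\xi$ satisfies (A3) if $p\ne2$. We write
$\CA v=-\dv a(\nabla v)$. Constants $C$ depend only on $a,d,p$.

\begin{lm}\label{lm4.1}
There are $\delta_0,L>0$ such that for every unit vector $e$ there is
an $L$-Lipschitz function $\phi\ge0$, vanishing outside the unit ball
$B$, with
\[
\int_B|e-a(\nabla\phi)|\,dx\le|B|-\delta_0.
\]
\end{lm}
\begin{proof}
Fix $e$ and put $F=e\cdot a$. By (A3) there are $\xi,\eta$ with
$F(\xi+\eta)+F(\xi-\eta)\ne2F(\xi)$. Take a Lipschitz $\phi_0\ge0$
supported in $B$ with $\nabla\phi_0=\xi$ on a ball $B'\subset B$, and
put
\[
\phi_n(x)=\phi_0(x)+\min\{n^{-1}\dist(n\eta\cdot x,\mathbb Z),\,
\dist(x,\BR^d\setminus B')\}.
\]
Then
\[
\int\big(F(\nabla\phi_n)-F(\nabla\phi_0)\big)\,dx\to
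\frac{|B'|}2\big(F(\xi+\eta)+F(\xi-\eta)-2F(\xi)\big)\ne0.
\]
So $\int F(\nabla\phi)\,dx\ne0$ for $\phi$ equal to some $\phi_n$,
$n\ge0$. As $F$ is odd, replacing $\phi(x)$ by $\phi(-x)$ if necessary
makes the integral positive. By compactness of the sphere there are
$c>0$ and finitely many such functions with the property that for
every $e$ one of them satisfies $\int e\cdot a(\nabla\phi)\,dx\ge c$.
Since $|e-y|\le1-e\cdot y+|y|^2/2$, for this function
\[
\int_B|e-t\,a(\nabla\phi)|\,dx\le|B|-ct+Ct^2,\qquad t>0.
\]
Fix a small $t$ and replace $\phi$ by $t^{1/(p-1)}\phi$.
\end{proof}

Let $\RR$ be the space of distributions on $D$ of the form $S=-\dv R$
with $R\in L^1(D;\BR^d)$, and let $[S]$ be the infimum of
$\|R\|_{L^1}$ over all such $R$. Convergence in the norm $[\,\cdot\,]$
implies convergence of distributions. Using the gradient of the
Newtonian potential one sees that $\MM_b(D)\subset\RR$. By a
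{\em dipole} of mass $m>0$ and length $\ell=|x-y|>0$ we mean a measure
$m(\delta_y-\delta_x)$ such that the segment joining $x$ and $y$ lies
in $D$.

\begin{lm}\label{lm4.2}
{\rm(i)} If $\pi\in\MM_b(D)$ is carried by a closed ball
$B\subset D$ of radius $r$ and $\pi(B)=0$, then
$[\pi]\le2r\|\pi\|_{TV}$.

{\rm(ii)} Let $S\in\RR$, $[S]<\alpha$ and $\varepsilon>0$. There is a
nonempty finite family of dipoles $P_i$, with masses
$m_i\le\varepsilon$ and lengths $\ell_i\le\varepsilon$, such that
$\sum_im_i\ell_i<\alpha$ and $[S-\sum_iP_i]<\varepsilon$.
\end{lm}
\begin{proof}
(i) For smooth $\psi$,
\[
\int\psi\,d\pi=\int_B\fint_B\int_0^1
\nabla\psi(z+t(y-z))\cdot(y-z)\,dt\,dz\,\pi(dy).
\]
The right-hand side is the integral of $\nabla\psi$ against a vector
measure of variation at most $2r\|\pi\|_{TV}$. This measure is
absolutely continuous, because $z\mapsto z+t(y-z)$ is an invertible
affine map for $t<1$.

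(ii) Write $S=-\dv R$ with $\|R\|_{L^1}<\alpha$. Approximate $R$ in
$L^1$ by a nonempty finite sum of fields $ce\mathbf 1_Q$, where $c>0$,
$|e|=1$, and $Q\subset D$ is a closed cube of side
$\ell\le\varepsilon$ with an edge parallel to $e$. This can be done
with $\sum c|Q|<\alpha$. For a suitable face $Q'$ of $Q$,
\[
\int_Qce\cdot\nabla\psi\,dx=c\int_{Q'}(\psi(x+\ell e)-\psi(x))\,dx.
\]
Divide $Q'$ into small cubes and replace the last integral by its
Riemann sum. This gives dipoles with $\sum m_i\ell_i=c|Q|$. As the
mesh tends to zero, so do the masses and, by (i), the error in $\RR$.
\end{proof}

The next lemma cancels a fixed fraction of a dipole by a function
which has almost no energy below a prescribed level.

\begin{lm}\label{lm4.3}
There is $\delta\in(0,1)$ with the following property. Let $P$ be a
dipole of mass $m\le1$ and length $\ell$, and let $\varepsilon>0$,
$K\ge1$. Then there is a Lipschitz function $v\ge0$ with compact
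support in $D$ such that
\begin{enumerate}
\item[\rm(i)] $|\{v>0\}|\le\varepsilon$ and
$\int|\nabla v|^{p-1}\,dx\le Cm\ell$,
\item[\rm(ii)] $[P-\CA v]\le(1-\delta)m\ell$,
\item[\rm(iii)] $\int|\nabla T_K(v)|^p\,dx\le\varepsilon$, and
$\int|\nabla T_k(v)|^p\,dx\le\varepsilon+C\ell k^\theta$ for all $k>K$.
\end{enumerate}
\end{lm}
\begin{proof}
Let $P=m(\delta_y-\delta_x)$, let $\Sigma$ be the segment joining $x$
and $y$, and put $e=(y-x)/\ell$, $\varrho=\dist(\cdot,\Sigma)$. Let
$\omega$ be the volume of the unit ball of $\BR^{d-1}$ and put
$\delta=\delta_0/(8\omega)$. Decreasing $\delta_0$ and $\varepsilon$,
we may assume that $4\delta<1$ and
$\Lambda|D|^{1/p}\varepsilon^{1/p'}\le\delta m\ell$.

Since $p\le d-1$, the segment $\Sigma$ has zero capacity (see
\cite{MZ}). So there is $\zeta\in C_c^\infty(D)$ with $0\le\zeta\le1$,
equal to $1$ near $\Sigma$, such that
\[
|\{\zeta>0\}|\le\varepsilon,\qquad
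K^p\int|\nabla\zeta|^p\,dx\le\varepsilon.
\]
For a large integer $n$ put
\[
r=\frac\ell{2n},\qquad\tau=\frac m{\omega r^{d-1}},\qquad
h=r\tau^{1/(p-1)}=\Big(\frac m{\omega r^{d-p}}\Big)^{1/(p-1)},
\qquad\beta=\frac d{p-1}.
\]
Let $\phi$ be the function of Lemma \ref{lm4.1}, let
$z_i=x+(2i-1)re$, and let $c_0\in(0,1)$ be a constant to be fixed
below. Define
\[
v'=c_0h\min\{1,(r/\varrho)^\beta\},\qquad
v''=h\sum_{i=1}^n\phi\Big(\frac{\cdot-z_i}r\Big),\qquad
v=K\zeta+(v'-K)^++v''.
\]
For $k\le c_0h$ put $\varrho_k=r(c_0h/k)^{1/\beta}$. As $n\to\infty$ we
have $h\to\infty$ and $\varrho_K=O(r^{p/d})\to0$. So for large $n$ we
have $c_0h>K$, $\varrho_K\le\ell$, and $\zeta=1$ on
$\{\varrho\le\varrho_K\}$. Consequently,
\[
v=c_0h+v''\ \text{ on }\{\varrho\le r\},\quad
v=v'\ \text{ on }\{r\le\varrho\le\varrho_K\},\quad
v=K\zeta\ \text{ on }\{\varrho\ge\varrho_K\}.
\]
For $s\le\ell$ the surface $\{\varrho=s\}$ has area at most
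$C\ell s^{d-2}$. Therefore
\[
\Lambda\int_{\{r<\varrho<\varrho_K\}}|\nabla v|^{p-1}\,dx
\le C\ell(c_0h)^{p-1}r^d\int_r^\infty s^{-p-1}\,ds
\le Cc_0^{p-1}m\ell.
\]
Fix $c_0$, depending only on $a,d,p$, so that the right-hand side is
at most $\delta m\ell$. By H\"older's inequality the same bound holds
for $\Lambda\int|K\nabla\zeta|^{p-1}\,dx$. Also
$\int|\nabla v''|^{p-1}\,dx\le Cn\tau r^d\le Cm\ell$. This proves (i).

Let $Y$ be the cylinder with axis $\Sigma$ and radius $r$, and let
$R=\tau e\mathbf 1_Y$. Then $\|R\|_{L^1}=m\ell$. The distribution
$-\dv R$ is the difference of the uniform measures of mass $m$ on the
two bases of $Y$. By Lemma \ref{lm4.2}(i),
$[P+\dv R]\le8mr\le\delta m\ell$ for large $n$. The balls $B(z_i,r)$
are disjoint and lie in $Y$, so by homogeneity and Lemma \ref{lm4.1},
\[
\|R-a(\nabla v'')\|_{L^1}\le m\ell-n\tau r^d\delta_0=(1-4\delta)m\ell.
\]
We saw above that
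$\|a(\nabla v)-a(\nabla v'')\|_{L^1}\le2\delta m\ell$. Adding the three
estimates gives (ii).

The first part of (iii) holds because $T_K(v)=K\zeta$. Let
$K<k\le c_0h$. Since $1/\beta\le(p-1)/(d-p)$ and $m\le1$,
\begin{equation}\label{eq4.1}
\varrho_k\le r(h/k)^{(p-1)/(d-p)}\le Ck^{-(p-1)/(d-p)}.
\end{equation}
On $\{K<v<k\}=\{\varrho_k<\varrho<\varrho_K\}$ we have
$v=k(\varrho_k/\varrho)^\beta$. Hence
\[
\int_{\{K<v<k\}}|\nabla v|^p\,dx
\le C\ell k^p\varrho_k^{\beta p}\int_{\varrho_k}^\infty
s^{d-2-p-\beta p}\,ds
\le C\ell k^p\varrho_k^{d-1-p}\le C\ell k^\theta.
\]
In the last step we used \eqref{eq4.1}, the inequality $d-1-p\ge0$ and
the identity $p-\frac{(p-1)(d-1-p)}{d-p}=\theta$. For $k>c_0h$ it
remains to add
\[
\int|\nabla v''|^p\,dx\le C\ell h^pr^{d-1-p}\le C\ell h^\theta
\le C\ell k^\theta,
\]
where we used $r\le Ch^{-(p-1)/(d-p)}$.
\end{proof}

\begin{tw}\label{th4.4}
Let $1<p\le d-1$ and assume {\rm(A1), (A3)}. Let $\mu\in\MM_b(D)$,
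let $u_0\in C_c^\infty(D)$ be nonnegative and let
$\varepsilon\in(0,1)$. Then \eqref{eq1.1} has a weak solution
$u\ge u_0$ such that $|\{u\ne u_0\}|\le\varepsilon$,
$|\nabla u|^{p-1}\in L^1(D)$ and \eqref{eq1.3} holds. In particular,
there are infinitely many nonnegative weak solutions satisfying
\eqref{eq1.3}.
\end{tw}
\begin{proof}
By continuity and homogeneity of $a$, for every $\eta>0$ there is
$C_\eta$ such that
\[
|a(\xi+\xi')-a(\xi)-a(\xi')|\le\eta|\xi'|^{p-1}+C_\eta|\xi|^{p-1}.
\]
The left-hand side vanishes for $\xi'=0$. Hence, by Lemma
\ref{lm4.3}(i), for a given Lipschitz function $U$ and a given dipole
the function $v$ of that lemma satisfies
\begin{equation}\label{eq4.2}
\|a(\nabla U+\nabla v)-a(\nabla U)-a(\nabla v)\|_{L^1}
\le\delta m\ell/4,
\end{equation}
provided the parameter $\varepsilon$ of the lemma is small enough.

We construct $u_j=u_0+v_1+\dots+v_j$ in stages $s=0,1,\dots$ Choose
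$\alpha_0>[\mu-\CA u_0]$ and put $\alpha_s=(1-\delta/2)^s\alpha_0$.
Suppose that the function $U$ built before stage $s$ satisfies
$[\mu-\CA U]<\alpha_s$. By Lemma \ref{lm4.2} there are finitely many
dipoles $P_j$ with $m_j\le1$, $\ell_j\le2^{-s}$ and
\[
\sum_jm_j\ell_j<\alpha_s,\qquad
\Big[\mu-\CA U-\sum_jP_j\Big]<\delta\alpha_s/4.
\]
We number them consecutively after the dipoles of the earlier stages
and treat them one at a time. Given $u_{j-1}$, choose
$K_j\ge K_{j-1}+1$, where $K_0=0$, so large that
\begin{equation}\label{eq4.3}
\|\nabla u_{j-1}\|_{L^p}\le K_j^{\theta/p}/j.
\end{equation}
Let $v_j$ be given by Lemma \ref{lm4.3} for $P_j$, $K_j$ and a number
$\varepsilon_j\le(2^{-j}\varepsilon)^p$ so small that \eqref{eq4.2}
holds for $u_{j-1}$ and $v_j$. The function $U'$ obtained at the end
of the stage satisfies
\[
[\mu-\CA U']<\frac\delta4\alpha_s+(1-\delta)\alpha_s
+\frac\delta4\alpha_s=\alpha_{s+1},
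\]
so the construction can be continued.

Put $u=\lim_ju_j$. Since $\sum_j|\{v_j>0\}|\le\varepsilon$, we have
$|\{u\ne u_0\}|\le\varepsilon$, and the sets $\{u=u_j\}$ increase to a
set of full measure. Let $K_j\le k<K_{j+1}$ and $n\ge j$. All the
summands are nonnegative, so $u_n<k$ implies $v_i<k$ for $i\le n$.
By \eqref{eq4.3} and Lemma \ref{lm4.3}(iii),
\[
\|\nabla T_k(u_n)\|_{L^p}
\le\|\nabla u_{j-1}\|_{L^p}+\sum_{i=j}^n\|\nabla T_k(v_i)\|_{L^p}
\le\big(j^{-1}+C\ell_j^{1/p}\big)k^{\theta/p}+1.
\]
Letting $n\to\infty$ shows that $u\in\TT(D)$. Since $\ell_j\to0$, it
also gives \eqref{eq1.3}.

Finally, by \eqref{eq4.2} and Lemma \ref{lm4.3}(i),
\[
\sum_j\|a(\nabla u_j)-a(\nabla u_{j-1})\|_{L^1}
\le C\sum_jm_j\ell_j\le C\sum_s\alpha_s<\infty.
\]
As $\nabla u=\nabla u_j$ a.e. on $\{u=u_j\}$, it follows that
$a(\nabla u_j)\to a(\nabla u)$ in $L^1(D)$. Since $\alpha_s\to0$, we
conclude that $\CA u=\mu$. For the last assertion take $u_0=n\psi$,
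$n\in\mathbb N$, with a fixed nonzero $\psi\ge0$ in $C_c^\infty(D)$
and $2\varepsilon<|\{\psi>0\}|$.
\end{proof}

If $p\ge2$, the proof shows that $\nabla u_j\to\nabla u$ in
$L^{p-1}(D)$. So $u\in W^{1,p-1}_0(D)$, and $\nabla u$ is the usual
distributional gradient.

\begin{wn}\label{cor4.5}
Let $d\ge3$ and $\eta>0$. There are a measurable $c:D\to[1,1+\eta]$
and a nonzero nonnegative $u\in W^{1,1}_0(D)$ such that
$\dv(c\nabla u)=0$ in the sense of distributions,
$T_k(u)\in H^1_0(D)$ for all $k$, and
$\int_D|\nabla T_k(u)|^2\,dx=o(k^{(d-1)/(d-2)})$.
\end{wn}
\begin{proof}
The field $a(\xi)=(1+\eta\xi_1^2/|\xi|^2)\xi$ satisfies (A1) and (A3)
with $p=2$. Indeed, $(e\cdot\xi)\xi_1^2/|\xi|^2$ is not identically
zero and vanishes to second order on $\{\xi_1=0\}\setminus\{0\}$, so
it is not linear. Let $u$ be a nonzero solution given by Theorem
\ref{th4.4} for $\mu=0$. Put $c=1+\eta(\partial_1u)^2/|\nabla u|^2$
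where $\nabla u\ne0$, and $c=1$ elsewhere.
\end{proof}

\section{Applications}\label{sec5}

Throughout this section $D$ satisfies (D). Let $f:D\times\BR\to\BR$ be
a Carath\'eodory function, nonincreasing in the second variable, and
write $f_u=f(\cdot,u)$. We call $u$ a weak solution of
\begin{equation}\label{eq5.1}
-\dv a(x,\nabla u)=f_u+\mu\ \text{ in }D,\qquad
u=0\ \text{ on }\partial D
\end{equation}
if $f_u\in L^1(D)$ and $u$ is a weak solution of \eqref{eq1.1} with
the measure $f_u\,dx+\mu$.

\begin{stw}\label{prop5.1}
Assume {\rm(A1), (A2)} and let $\mu\in\MM_b(D)$ be diffuse. Then
\eqref{eq5.1} has at most one weak solution satisfying {\rm(E)}.
\end{stw}
\begin{proof}
Once Theorem \ref{th3.3} is available, the usual argument applies. Let
$u_1,u_2$ be such solutions and let $b_i=a(\cdot,\nabla u_i)$. By that
theorem they satisfy \eqref{eq1.2} and
$\int_{\{n<|u_i|<2n\}}|\nabla u_i|^p\,dx=o(n)$. The function
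$w_n=T_1(u_1-u_2)h_n(u_1)h_n(u_2)$ belongs to $W(u_1)\cap W(u_2)$, and
$(f_{u_1}-f_{u_2})w_n\le0$. Subtracting the two identities
\eqref{eq2.3} and using H\"older's inequality, we get
\[
\int_{\{|u_1-u_2|<1\}}h_n(u_1)h_n(u_2)\,
(b_1-b_2)\cdot(\nabla u_1-\nabla u_2)\,dx
\le\frac Cn\,n^{1/p'}o(n^{1/p})\to0.
\]
By (A2), $\nabla u_1=\nabla u_2$ a.e. on $\{|u_1-u_2|<1\}$. Hence
$\int|\nabla w_n|^p\,dx\le Cn^{1-p}$. By Poincar\'e's inequality
$w_n\to0$, and so $u_1=u_2$.
\end{proof}

\begin{tw}\label{th5.2}
Assume {\rm(A1), (A2)} and let $\mu\in\MM_b(D)$. Problem \eqref{eq1.1}
has exactly one weak solution satisfying {\rm(E)} in each of the
following cases:
\begin{enumerate}
\item[\rm(i)] $\mu$ is diffuse, for instance $\mu\in L^1(D)$,
\item[\rm(ii)] $p=2$ and $a(x,\xi)$ is linear in $\xi$,
\item[\rm(iii)] $2<p<d$, $D$ is a Lipschitz domain and
$a(x,\xi)=c(x)|\xi|^{p-2}\xi$.
\end{enumerate}
\end{tw}
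\begin{proof}
By Theorem \ref{th3.3} the solutions in question are the renormalized
ones. One exists by \cite[Theorem 3.1]{DMOP}. It is unique by
Proposition \ref{prop5.1} in case (i), by \cite[Theorem 10.1]{DMOP} in
case (ii), and by \cite[Theorem 1]{DKM} in case (iii).
\end{proof}

Theorems \ref{th4.4} and \ref{th5.2} tell us exactly when the entropy
condition of \cite{BBGGPV} can be dropped for the $p$-Laplacian.

\begin{wn}
Let $1<p\le d$, $p\ne2$, and let $\mu\in L^1(D)$. The Dirichlet
problem for $-\Delta_pu=\mu$ has exactly one weak solution if $p>d-1$,
and infinitely many if $p\le d-1$.
\end{wn}

We now turn to the setting of \cite{KR}. Let $p=2$ and let
$a(x,\xi)=(a_{ij}(x))\xi$, where the matrix is symmetric, bounded and
uniformly elliptic. Let $(X,P_x)$ be the diffusion, with life-time
$\zeta$, associated with the Dirichlet form
$\int_Da(x,\nabla u)\cdot\nabla v\,dx$ on $H^1_0(D)$. Let
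$\mu\in\MM_b(D)$ be diffuse, with additive functional $A^\mu$, and
assume that $\sup_{|y|\le r}|f(\cdot,y)|\in L^1(D)$ for every $r>0$.
By \cite[Theorem 5.14]{KR}, problem \eqref{eq5.1} has a probabilistic
solution $u$. It is quasi-continuous, $f_u\in L^1(D)$, and
\begin{equation}\label{eq5.2}
u(x)=E_x\int_0^\zeta f_u(X_t)\,dt+E_x\int_0^\zeta dA^\mu_t
\qquad\text{for q.e. }x\in D.
\end{equation}

\begin{wn}
If $d=2$, the probabilistic solution is the only weak solution of
\eqref{eq5.1}. If $d\ge3$, it is the only weak solution such that
\[
\int_D\frac{|\nabla u|^2}{(1+|u|)^{(d-1)/(d-2)}}\,dx<\infty,
\]
and in general the exponent cannot be increased.
\end{wn}
\begin{proof}
By \cite[Proposition 5.9]{KR} and its proof, the function
\eqref{eq5.2} satisfies \eqref{eq1.2} and is the q.e. limit of
variational solutions $u_n\in H^1_0(D)$ whose data converge to
$f_u\,dx+\mu$ in total variation. The $u_n$ satisfy \eqref{eq1.2}
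uniformly, so they are bounded in $W^{1,q}_0(D)$ for $1<q<d/(d-1)$.
Passing to the limit in the linear equation shows that $u$ is a weak
solution. Uniqueness follows from Proposition \ref{prop5.1}. The last
assertion follows from Corollary \ref{cor4.5}, with $f=0$ and $\mu=0$.
\end{proof}

\begin{uw}
Estimate \eqref{eq1.2} is proved in \cite{KR} for all transient
regular Dirichlet forms. Our arguments use locality and the geometry
of spheres. We do not know whether the estimate also characterizes
probabilistic solutions for nonlocal or degenerate forms.
\end{uw}

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi, N. Fusco, Semicontinuity problems in the
calculus of variations, Arch. Rational Mech. Anal. 86 (1984) 125--145.

\bibitem{AFS} K. Astala, D. Faraco, L. Sz\'ekelyhidi Jr., Convex
integration and the $L^p$ theory of elliptic equations, Ann. Sc. Norm.
Super. Pisa Cl. Sci. (5) 7 (2008) 1--50.

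\bibitem{BS} P. Bella, M. Sch\"affner, Local boundedness and Harnack
inequality for solutions of linear nonuniformly elliptic equations,
Comm. Pure Appl. Math. 74 (2021) 453--477.

\bibitem{BBGGPV} P. B\'enilan, L. Boccardo, T. Gallou\"et, R. Gariepy,
M. Pierre, J.L. V\'azquez, An $L^1$-theory of existence and uniqueness
of solutions of nonlinear elliptic equations, Ann. Scuola Norm. Sup.
Pisa Cl. Sci. (4) 22 (1995) 241--273.

\bibitem{BG} L. Boccardo, T. Gallou\"et, Nonlinear elliptic and
parabolic equations involving measure data, J. Funct. Anal. 87 (1989)
149--169.

\bibitem{BGO} L. Boccardo, T. Gallou\"et, L. Orsina, Existence and
uniqueness of entropy solutions for nonlinear elliptic equations with
measure data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996)
539--551.

\bibitem{CT} M. Colombo, R. Tione, Non-classical solutions of the
$p$-Laplace equation, arXiv:2201.07484.

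\bibitem{DMOP} G. Dal Maso, F. Murat, L. Orsina, A. Prignet,
Renormalized solutions of elliptic equations with general measure
data, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 28 (1999) 741--808.

\bibitem{DKM} C. De Filippis, T. Kuusi, G. Mingione, SOLA are unique,
arXiv:2612.27173.

\bibitem{DHM} G. Dolzmann, N. Hungerb\"uhler, S. M\"uller, Uniqueness
and maximal regularity for nonlinear elliptic systems of $n$-Laplace
type with measure valued right hand side, J. Reine Angew. Math. 520
(2000) 1--35.

\bibitem{GIS} L. Greco, T. Iwaniec, C. Sbordone, Inverting the
$p$-harmonic operator, Manuscripta Math. 92 (1997) 249--258.

\bibitem{IS} T. Iwaniec, C. Sbordone, Weak minima of variational
integrals, J. Reine Angew. Math. 454 (1994) 143--161.

\bibitem{KKT} T. Kilpel\"ainen, T. Kuusi, A. Tuhola-Kujanp\"a\"a,
Superharmonic functions are locally renormalized solutions, Ann. Inst.
H. Poincar\'e Anal. Non Lin\'eaire 28 (2011) 775--795.

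\bibitem{Kinnunen} J. Kinnunen, The Hardy--Littlewood maximal function
of a Sobolev function, Israel J. Math. 100 (1997) 117--124.

\bibitem{KR} T. Klimsiak, A. Rozkosz, Dirichlet forms and semilinear
elliptic equations with measure data, J. Funct. Anal. 265 (2013)
890--925.

\bibitem{Lewis} J.L. Lewis, On very weak solutions of certain elliptic
systems, Comm. Partial Differential Equations 18 (1993) 1515--1537.

\bibitem{MZ} J. Mal\'y, W.P. Ziemer, Fine Regularity of Solutions of
Elliptic Partial Differential Equations, Amer. Math. Soc., Providence,
1997.

\bibitem{MS} S. Modena, L. Sz\'ekelyhidi Jr., Non-uniqueness for the
transport equation with Sobolev vector fields, Ann. PDE 4 (2018),
Paper No. 18.

\bibitem{Prignet} A. Prignet, Remarks on existence and uniqueness of
solutions of elliptic problems with right-hand side measures, Rend.
Mat. Appl. (7) 15 (1995) 321--337.

\bibitem{Serrin} J. Serrin, Pathological solutions of elliptic
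differential equations, Ann. Scuola Norm. Sup. Pisa (3) 18 (1964)
385--387.

\bibitem{Stampacchia} G. Stampacchia, Le probl\`eme de Dirichlet pour
les \'equations elliptiques du second ordre \`a coefficients
discontinus, Ann. Inst. Fourier (Grenoble) 15 (1965) 189--258.

\end{thebibliography}

\end{document}
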